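\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=15cm,totalheight=22cm,hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\G}{\mathrm{G}_2'}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Span}{\mathrm{span}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
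\numberwithin{equation}{section}

\begin{document}

\title[Weyl chamber length compactification]{Weyl chamber length compactification of the $\SO_0(2,3)$- and $\G$-Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the boundary of the Hitchin components of $\SO_0(2,3)$ and $\G$ in Parreau's compactification. Its points are exactly the mixed structures made of two flat Finsler metrics on a subsurface, defined by a quartic or sextic differential, and of a measured lamination with values in the Weyl chamber on the complement. We also extend Ouyang and Tamburelli's compactification by induced metrics to all components of maximal representations into $\SO_0(2,d+1)$, and to $\G$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and Main Results}

Let $S$ be a closed oriented surface of genus at least two and let $\Gamma=\pi_1(S)$. A Hitchin representation of $\Gamma$ into $\SO_0(2,3)$ preserves a unique maximal surface in $\h^{2,2}$. Ouyang and Tamburelli (\cite{OT}) used the length spectrum of this surface to compactify the Hitchin component. Their boundary consists of mixed structures, which are flat on a subsurface and laminar on the rest. A representation also has a length spectrum of its own, given by its eigenvalues. This one defines Parreau's Weyl chamber length compactification (\cite{Par}), the direct analogue of Thurston's, and it is a basic problem to describe its boundary geometrically (see \cite[Section 11]{Wie}). In this paper we solve that problem for $\SO_0(2,3)$ and for the split real group $\G$. \\

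We consider three families of conjugacy classes of representations: the space $\Max_d$ of maximal representations into $\SO_0(2,d+1)$ for $d\geq1$, the component $\Hit(\SO_0(2,3))$ of $\Max_2$, and $\Hit(\G)$. We set $k=4$ for the first two and $k=6$ for the third. Each representation $\rho$ determines a Riemann surface $X$, a conformal induced metric $g$ and a holomorphic $k$-differential (Section \ref{sec:background}). For $\gamma\in\Gamma$, let $\ell^0_\rho(\gamma)$ be its length for $g$. Let $\ell^1_\rho(\gamma)$ and $\ell^2_\rho(\gamma)$ be the logarithms of the spectral radius of $\rho(\gamma)$ on the standard representation $V$ and on $\Lambda^2V$. The pair $(\ell^1_\rho,\ell^2_\rho)$ is the Jordan projection. It takes values in the Weyl chamber
\[
\mathfrak a^+=\{(a,b)\ |\ c_ka\leq b\leq 2a\},\qquad c_4=1,\quad c_6=3/2 .
\]
The \emph{Weyl chamber boundary} is the set of projective limits of $(\ell^1_\rho,\ell^2_\rho)$ along \emph{diverging} sequences, that is, sequences leaving every compact set.

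Put $\zeta=e^{2\pi\sqrt{-1}/k}$ and $\chi_j(u)=\sqrt2\Re(\zeta^{-j}u)$. The three norms on $\C$
\[
F^0(u)=|u|,\qquad F^1(u)=\max_j\chi_j(u),\qquad F^2(u)=\max_j\,(\chi_j+\chi_{j+1})(u)
\]
are invariant under $\zeta$, and $(F^1,F^2)$ maps $\C$ onto $\mathfrak a^+$. A $k$-differential $q$ thus defines three Finsler metrics $F^r_q=F^r(q^{1/k})$. A \emph{flat piece} $(Z,q)$ is a subsurface of $S$ with a $k$-differential of finite area. It gives length functions $\ell^r_q$ on $\Gamma$, in which paths outside $Z$ have length zero (Section \ref{sec:flat}). Our main result is the following.

\begin{bigthm}\label{thmA}
Let $G=\SO_0(2,3)$ or $\G$. The Weyl chamber boundary of $\Hit(G)$ is exactly the set of projective classes of the nonzero functions
\[
\gamma\longmapsto\big(\ell^1_q(\gamma)+i(\nu^1,\gamma),\ \ell^2_q(\gamma)+i(\nu^2,\gamma)\big),
\]
where $(Z,q)$ is a flat piece and $\nu^1,\nu^2$ are measured laminations disjoint from $Z$ such that $c_k\nu^1\leq\nu^2\leq2\nu^1$ as measures. The points with $Z=S$ are dense in the boundary.
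\end{bigthm}

The same proof controls the induced metrics. It also applies to the largest eigenvalue of any maximal representation.

\begin{bigthm}\label{thmB}
Let $\rho_n$ be a diverging sequence in $\Max_d$, $d\geq1$, or in $\Hit(\G)$. After passing to a subsequence, there are numbers $t_n\to\infty$, a flat piece $(Z,q)$ and measured laminations $\nu^0,\nu^1$ disjoint from $Z$ such that
\[
\ell^r_{\rho_n}/t_n\longrightarrow\ell^r_q+i(\nu^r,\cdot)\not\equiv0\qquad\text{for }r=0,1 .
\]
Conversely, for each $r\in\{0,1\}$, every nonzero function of this form is such a limit in $\Hit(\G)$ if $k=6$, and in every connected component of $\Max_d$, $d\geq2$, if $k=4$.
\end{bigthm}

The main theorem of \cite{OT} is the case $r=0$ for $\Hit(\SO_0(2,3))$. Induced metrics were also treated for $\PSL(2,\R)\times\PSL(2,\R)$ by Ouyang (\cite{Ouy}) and for the Gothen components by Ouyang and Tamburelli (\cite{OTGothen}). All these results have their model in the work of Duchin, Leininger and Rafi (\cite{DLR}). On a fixed Riemann surface we obtain:

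\begin{bigthm}\label{thmC}
Let $q\neq0$ be a holomorphic $k$-differential on $X$, and let $\rho_t$ be representations in one of the three families with data $(X,tq)$. As $t\to\infty$, we have $t^{-1/k}\ell^r_{\rho_t}\to\ell^r_q$ for $r=0,1$, and also for $r=2$ in the Hitchin cases.
\end{bigthm}

For $\Hit(\SO_0(2,3))$, the eigenvalue asymptotics in Theorem \ref{thmC} were recently proved by Ma (\cite{Ma}) using Stokes matrices. That paper is the closest earlier work on Theorem \ref{thmA}. It treats rays only, and it leaves $\G$ as a question. For $\SL(3,\R)$, rays were treated by Loftin, Tamburelli and Wolf (\cite{LTWcubic}), and sequences asymptotic to rays by Reid (\cite{Reid}). Asymptotics away from the zeros of $q$ are due to Collier and Li (\cite{CL}). The whole Weyl chamber boundary was known for $\PSL(2,\R)\times\PSL(2,\R)$, by Burger, Iozzi, Parreau and Pozzetti (\cite{BIPP}). In Theorem \ref{thmA} the Riemann surface and the marking may degenerate in any way. \\

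The proof needs no analysis at the zeros of $q$. Each point of $\partial\Gamma$ defines two Busemann functions on $\widetilde S$, and we show that the first has gradient of norm at least one. Where $g$ is almost flat, this bound forces the boundary curve of $\rho$ to be close to a polygon. Both functions then decrease, in a common direction, at the largest rate allowed by $F^1_q$ and $F^2_q$. Following these directions computes the eigenvalues. The idea of comparing eigenvalues with a Finsler metric by compactness is Reid's (\cite{Reid}). Functions without critical points, built from components of flat sections, were used by Filip (\cite{Fil}). The combination of compactness with the Gauss--Bonnet formula appears in work of Lemistre (\cite{Lem}).

We do not prove that the compactification is a closed ball, nor that $q$ is determined by the limiting lengths. We also do not treat $\SL(3,\R)$, where the lengths are not symmetric.

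\section{Background}\label{sec:background}

Throughout, $\kappa$ is the curvature of $g$ and $K$ is the canonical bundle of $X$. We identify vectors of $V$ with flat sections over $\widetilde S$.

\subsection{Maximal surfaces in pseudo-hyperbolic space}
Let $\rho\in\Max_d$, and let $Q$ be the quadratic form of $V=\R^{2,d+1}$. By \cite{CTT}, $\rho$ preserves a unique complete spacelike maximal surface. We parametrize it by a map $x:\widetilde S\to\{Q=-1\}$, equivariant up to sign. Then $g$ is the induced metric and $X$ is its conformal class.

The flat bundle splits as $\R x\oplus TS\oplus N$. Reversing the sign of $Q$ on $\R x\oplus N$ gives the harmonic metric $H$. We write the flat connection as $D+\Psi$, where $D$ preserves $H$ and $\Psi=\varphi+\varphi^*$ is symmetric, $\varphi$ being the Higgs field. In a conformal coordinate whose vectors $\partial_1,\partial_2$ are orthonormal at a point, put $A=\II(\partial_1,\partial_1)$ and $B=\II(\partial_1,\partial_2)$. At this point
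\[
\kappa=-1+|A|^2+|B|^2,\qquad q=\big(|A|^2-|B|^2-2\sqrt{-1}\,H(A,B)\big)dz^4 ,
\]
where the second formula defines the quartic differential of $\rho$. The nonzero eigenvalues of $\sqrt2\varphi$ are the fourth roots of $q$.

We use two results from \cite{LT,LTW}. A complete maximal surface has $\kappa\leq0$, and if $\kappa$ vanishes at one point then the surface is the flat Barbot surface in a copy of $\h^{2,1}$. Moreover, pointed complete maximal surfaces in $\h^{2,d}$, modulo isometries, form a compact set for smooth convergence on compact sets.

\subsection{The $\G$-Hitchin component}
By \cite{Lab17}, the Hitchin components of $\SO_0(2,3)$ and $\G$ are parametrized by the pairs $(X,q)$, with $q$ a holomorphic $k$-differential. For $\G$ the Higgs bundle is $\bigoplus_{j=-3}^3K^j$ and the harmonic metric $H$ is diagonal (see \cite{Bar,Ev}). In unitary frames, $\varphi$ has nowhere zero entries $\alpha_j:K^j\to K^{j-1}$ and $\alpha_j:K^{1-j}\to K^{-j}$ for $j=1,2,3$. It also has an entry $\alpha_0$ mapping $K^{-3}\to K^2$ and $K^{-2}\to K^3$. With $a_j=|\alpha_j|^2$, the Hitchin equations are
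\begin{align*}
\partial\bar\partial\log a_1&=a_1-a_2,&\partial\bar\partial\log a_2&=2a_2-a_1-a_3-a_0,\\
\partial\bar\partial\log a_3&=2a_3-a_2,&\partial\bar\partial\log a_0&=2a_0-a_2 ,
\end{align*}
the last one holding where $a_0\neq0$. The maximum principle for $\log(2a_3/a_1)$ gives $2a_3=a_1$.

Let $x$ be a real unit section of $K^0$. It parametrizes a surface in $\h^{4,2}$, with induced metric $g=2a_1|dz|^2$. We normalize $q=16\alpha_0\alpha_1^2\alpha_2^2\alpha_3\,dz^6$, so that the nonzero eigenvalues of $\sqrt2\varphi$ are the sixth roots of $q$. For $f=a_2/a_1$ and $f_0=a_0/a_3$ we find
\begin{equation}\label{eq:toda}
\kappa=f-1,\quad|q|_g^2=f_0f^2,\quad\Delta_g\log f_0=2(f_0-1),\quad\Delta_g\log f=6f-5-f_0 .
\end{equation}
The maximum principle gives $f_0\leq1$ and then $5/6\leq f\leq1$, as in \cite{DL}.

A real flat section has components $v_j$ with $v_{-j}=\bar v_j$. They satisfy
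\begin{equation}\label{eq:flat}
\begin{gathered}
\partial v_0=-\alpha_1v_1,\qquad D'v_1=-\alpha_2v_2,\qquad D'v_2=-\alpha_3v_3-\alpha_0\bar v_3,\\
D''v_1=-\bar\alpha_1v_0,\qquad D''v_2=-\bar\alpha_2v_1 .
\end{gathered}
\end{equation}
The invariant quadratic form is $Q(v)=-v_0^2+2|v_1|^2-2|v_2|^2+2|v_3|^2$.

\subsection{The flat model}
In all three families, for $v\in V$ the function $h_v=H(v,x)$ on $\widetilde S$ satisfies $\Delta_gh_v=2h_v$.

The \emph{flat model} is the plane $\C$ with $g=|dz|^2$, $q=dz^k$ and the following data. There is a splitting $V=V_0\oplus\R e_1\oplus\dots\oplus\R e_k$, which is $H$-orthogonal at every point. On $V_0$ the metric $H$ is constant and $h_v=0$, while
\[
h_{e_j}=e^{-\chi_j},\qquad|e_j|_H=\sqrt k\,e^{-\chi_j}.
\]
The operator $\Psi(u)$ acts by $\chi_j(u)$ on $e_j$ and by zero on $V_0$. The form $Q$ is definite on $V_0$, and it pairs $e_j$ only with $e_{j+k/2}$, indices being taken modulo $k$. In the Hitchin cases $\dim V_0=1$. For $k=6$, the $e_j$ are weight vectors for the six short roots of $\G$.

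\begin{lemma}\label{lm:compact}
In each family, $-1\leq\kappa<0$, $|q|_g\leq1+\kappa$, and $|\Psi|_g$ is uniformly bounded. If $\rho_n$ are representations and $p_n\in\widetilde S$ are points with $\kappa(p_n)\to0$, then a subsequence of the pointed data converges smoothly on compact sets to the flat model.
\end{lemma}

\begin{proof}
For $\Max_d$ this follows from the results quoted above, since the flat model is the Barbot surface.

For $\G$ the weak inequalities follow from \eqref{eq:toda}. The surfaces $(\widetilde S,g)$ have bounded curvature and infinite injectivity radius. The functions $\log f$ and $\Delta_g\log f$ are bounded, and $q$ is bounded and holomorphic. Elliptic regularity in \eqref{eq:toda} therefore gives a smoothly convergent subsequence. In the limit $f$ takes the value $1$, and $\Delta_g\log f\geq6(f-1)$. The strong maximum principle gives $f\equiv1$, hence $f_0\equiv1$. Then $D$ is flat, and $\varphi$ is parallel and commutes with $\varphi^*$. The operator $\sqrt2\varphi$ cyclically permutes six orthonormal sections, one of which is $x$. Diagonalizing it gives the flat model.

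In both cases, a zero of $\kappa$ would make $S$ flat. So $\kappa<0$.
\end{proof}

Parallel transport along a path $c$ expands $\Lambda^rV$ by at most $\exp\int\psi^r(\dot c)$, where $\psi^r(u)$ is the sum of the $r$ largest eigenvalues of $\Psi(u)$. For a loop $c$ in the class of $\gamma$ and $r=1,2$ this gives
\begin{equation}\label{eq:upper}
\ell^r_\rho(\gamma)\leq\int_c\psi^r(\dot c),\qquad\text{and so}\qquad\ell^r_\rho\leq C\ell^0_\rho
\end{equation}
with $C$ depending only on the family.

\subsection{Boundary curves}
All our representations are Anosov (\cite{Lab06,CTT,GW}). There is a continuous equivariant map $\xi$ from $\partial\Gamma$ to the isotropic lines of $V$, depending continuously on $\rho$, such that $\xi(\gamma^+)$ is the attracting line of $\rho(\gamma)$. If $0\neq v\in\xi(y)$, then $|v|_H\to\infty$ along every quasi-geodesic ray whose endpoint is not $y$.

In the Hitchin cases $\dim V=k+1$, and $\xi$ is a Frenet curve (\cite{Lab06}). Its image is a $C^1$ curve, whose tangent lines are given by planes $\xi^2(y)\subset V$. The plane $\xi^2(\gamma^+)$ is the attracting plane of $\rho(\gamma)$. For distinct points $y,y_1,\dots,y_{k-1}$,
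\begin{equation}\label{eq:frenet}
V=\xi^2(y)\oplus\xi(y_1)\oplus\dots\oplus\xi(y_{k-1}).
\end{equation}
The planes $\xi^2(y)$ are isotropic, and for $\G$ the invariant cross product vanishes on them. Both facts hold for attracting planes by comparing weights, and they extend by continuity.

\subsection{Geodesic currents}
Fix an auxiliary hyperbolic metric on $S$ and a filling collection $\delta$ of simple closed curves. We use the following facts (\cite{Bon,Otal}). The intersection form $i$ on geodesic currents is continuous and bilinear, and weighted closed curves are dense. The set $\{\mu\ |\ i(\mu,\delta)\leq1\}$ is compact. A current is determined by its intersection numbers with closed curves. It is a measured lamination if and only if its self-intersection is zero. The geodesics that are asymptotic to a closed geodesic, but distinct from it, have measure zero.

A negatively curved metric, or a flat metric with cone angles at least $2\pi$, has a current $L$ such that $i(L,\gamma)$ is the length of $\gamma$ and $i(L,L)=\frac\pi2\Area$ (\cite{Otal,BL}; see \cite[Section 2.3]{OT}). Finally, $\ell^1_\rho$ and $\ell^2_\rho$ are intersection numbers with currents when $\rho$ is Hitchin (\cite{MZ}). The same holds for $\ell^1_\rho$ when $\rho$ is maximal (\cite{BP}).

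\section{Length spectrum compactification of flat Finsler metrics}\label{sec:flat}

\subsection{Flat pieces}
A \emph{flat piece} $(Z,q)$ consists of the following data. The open set $Z$ is a union of components of the complement of a geodesic multicurve; it may be empty or equal to $S$. Each component $W$ carries the structure of a punctured Riemann surface. On each $W$, $q$ is a nonzero holomorphic $k$-differential with poles of order less than $k$ at the punctures. A lamination disjoint from $Z$ may contain curves of $\partial Z$.

Let $\widehat W$ be the completion of the universal cover $\widetilde W\subset\widetilde S$ for the metric $|q|^{2/k}$. It is a CAT(0) space with one added point, of infinite cone angle, for each boundary line of $\widetilde W$. Let $d^r$ be the distance on $\widehat W$ defined by $F^r_q$.

If $\gamma$ is homotopic into $W$, let $\ell^r_q(\gamma)$ be its translation length for $d^r$. This is the infimum of the $F^r_q$-lengths of its representatives in $W$ that avoid the zeros of $q$. For any other $\gamma$, the geodesic representative meets $Z$ in finitely many arcs. Each arc determines two added points of some $\widehat W$, and we let $\ell^r_q(\gamma)$ be the sum of the corresponding distances $d^r$.

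For closed surfaces, the next lemma is a theorem of Pozzetti and Shi (\cite{PS}).

\begin{lemma}\label{lm:crofton}
The CAT(0) geodesics of $\widehat W$ minimize $F^r_q$-length.
\end{lemma}

\begin{proof}
Any symmetric norm on the plane has the form $\int|\Im(e^{-\sqrt{-1}\theta}u)|\,dm(\theta)$, for a finite measure $m$ on directions. For $F^r$ we may take $m$ invariant under $\zeta$. Together with the transverse measure in each direction, $m$ defines a measure on the straight lines of $\widehat W$. The $F^r_q$-length of a path is the integral of its number of crossings with these lines.

Almost every line avoids the singular points. It is then a complete geodesic which divides $\widehat W$ in two, and it crosses a given geodesic segment at most once. If it does cross the segment, it separates the endpoints, and so it meets every path joining them.
\end{proof}

Let $Z_\eta\subset Z$ be the compact set of points at distance at least $\eta$ from the zeros and the punctures.

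\begin{lemma}\label{lm:lower}
There is a constant $C$, depending on $(Z,q)$, with the following property for small $\eta$. Given $\gamma\in\Gamma$ and $p\in\widetilde S$, the part lying over $Z_\eta$ of any path from $p$ to $\gamma^Np$ has $F^r_q$-length at least $(1-C\eta)N\ell^r_q(\gamma)-O(1)$, as $N\to\infty$. In particular, the part in $Z_\eta$ of any loop homotopic to $\gamma$ has length at least $(1-C\eta)\ell^r_q(\gamma)$.
\end{lemma}

\begin{proof}
Map $\widetilde S$ to $\widehat W$ by collapsing each component of $\widetilde S\setminus\widetilde W$ to the corresponding added point. The $\eta$-balls around the singular points of $\widehat W$ have $d^r$-diameter $O(\eta)$, and their mutual distances are bounded below. Take a path of length $l$ outside these balls. Each time it enters a ball, replace the portion up to its last exit from that ball by a path of length $O(\eta)$. This is done $O(l+1)$ times. Hence the endpoints are at distance at most $l+O(\eta)(l+1)$.

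If $\gamma$ is homotopic into $W$, this proves the lemma. Otherwise, apply the estimate in each lift of a component of $Z$ that is crossed by the axis of $\gamma$, and add. The additive errors $O(\eta)$ are absorbed because distinct added points are a definite distance apart.
\end{proof}

\begin{lemma}\label{lm:arcs}
Let $\mu$ be a current such that $i(\mu,\gamma)=\ell^r_q(\gamma)$ for every $\gamma$ homotopic into $Z$. Then $\mu=\mu_Z+\nu$, where $\mu_Z$ is carried by geodesics in $Z$, $\nu$ is carried by geodesics disjoint from $Z$, and $i(\mu_Z,\gamma)=\ell^r_q(\gamma)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Since $i(\mu,\partial Z)=0$, the decomposition exists, and $i(\mu_Z,\cdot)=\ell^r_q$ on curves in $Z$. Let $\alpha,\alpha'$ be distinct boundary lines of $\widetilde W$, with added points $P,P'$. Let $m$ be the $\mu_Z$-measure of the geodesics in $\widetilde W$ that separate $\alpha$ from $\alpha'$. If $\gamma$ crosses $\partial Z$, then $i(\mu_Z,\gamma)$ is the sum of such numbers over the arcs of $\gamma\cap Z$. So it suffices to show that $m=d^r(P,P')$.

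Let $a,a'$ generate the stabilizers of $\alpha,\alpha'$, and let $s$ be the common perpendicular of these lines. The curve $\gamma_N=a'^Na^N$ is represented by two copies of $s$ and two paths along $\partial W$. Hence $i(\mu_Z,\gamma_N)\leq2m$. Consider the $\gamma_N$-invariant lift of this loop through $s$. For large $N$, the rest of the lift runs along $\alpha$ and $\alpha'$ and then stays in small neighborhoods of one endpoint of each. A fixed compact set of separating geodesics, with no endpoint on $\alpha$ or $\alpha'$, thus meets the lift only in $s$. The same holds at the second copy of $s$. Therefore $i(\mu_Z,\gamma_N)\to2m$.

For large $N$, the CAT(0) axis of $\gamma_N$ is a concatenation of translates of $[P,P']$, because the angles at the added points exceed $\pi$. By Lemma \ref{lm:crofton}, $\ell^r_q(\gamma_N)=2d^r(P,P')$.
\end{proof}

\subsection{Degeneration of flat metrics}
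A \emph{neck} is an annulus $\{zw=s,\ |z|,|w|\leq1\}$. Let $q=f(z)(dz/z)^k$ on a neck, with $f$ bounded and with constant Laurent coefficient $c$. Then $f=c+O(|z|+|w|)$ for $|z|,|w|\leq1/2$. Some $k$-th roots of $f$ and of $c$ differ by at most $|f-c|^{1/k}$, so
\begin{equation}\label{eq:neck}
F^r_q=F^r(c^{1/k}dz/z)+O\big((|z|+|w|)^{1/k}\big)|dz/z| .
\end{equation}
In particular, the area of the region $\{|z|,|w|\leq\eta\}$ is
\begin{equation}\label{eq:neckarea}
O\big(|c|^{2/k}\log(1/|s|)+\eta^{2/k}\big).
\end{equation}
The constants depend only on the bound for $f$.

\begin{prop}\label{prop:plumb}
Let $(Z,q)$ be a flat piece. Let $\beta_j$ be pairwise disjoint simple closed geodesics, disjoint from $Z$, and let $u_j\in\C$. There are holomorphic $k$-differentials $q_s$ on closed marked Riemann surfaces such that, as $s\to0$, we have $\Area(q_s)\to\Area(q)$ and
\[
\ell^r_{q_s}\longrightarrow\ell^r_q+\sum_jF^r(u_j)\,i(\beta_j,\cdot)\qquad\text{for }r=0,1,2 .
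\]
\end{prop}

\begin{proof}
Add curves with $u_j=0$ until the $\beta_j$ include $\partial Z$ and cut $S\setminus Z$ into pairs of pants. Pinching the $\beta_j$ gives a stable curve $X_0$, on which we extend $q$ by zero. Open each node to a neck $zw=s$ with $s>0$. This gives marked surfaces $X_s$.

The spaces of $k$-differentials on the $X_s$ form a vector bundle, including at $s=0$, where poles of order $k$ with matching leading coefficients are allowed. The constant Laurent coefficients $c_j$ in the necks are continuous linear forms on this bundle. They are independent at $s=0$, because $H^1(K^k((k-1)P))=0$ on each component with divisor of punctures $P$. Put $T=\log(1/s)$. We can therefore choose $q_s\to q$ with $c_j=(u_j/T)^k$. The areas converge by \eqref{eq:neckarea}.

For the upper bound, represent $\gamma$ by almost shortest paths in $Z$, fixed arcs in the pants, and segments $\arg z=\mathrm{const}$ across the necks. Join these along the circles $|z|=\eta$ and $|w|=\eta$. By \eqref{eq:neck}, each segment has length $F^r(u_j)+O(\eta^{1/k})+o(1)$, and the joins have length $O(\eta^{1/k})+o(1)$. Letting $s\to0$ and then $\eta\to0$ gives the upper bound.

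For the lower bound, fix $\eps>0$. If $u_j\neq0$, then $|f-c_j|\leq\eps|c_j|$ on a middle annulus of the neck, which has height $T'=T-O(\log T)$ in the coordinate $\log z$. The CAT(0) geodesic of $\gamma$ for $q_s$ crosses this annulus at least $i(\beta_j,\gamma)$ times. A crossing on which $\log z$ changes by $\pm(T'+\sqrt{-1}\theta)$ has $F^r_{q_s}$-length at least
\[
(1-O(\eps))\,F^r\big(u_j(T'+\sqrt{-1}\theta)/T\big).
\]
The part of the geodesic in $Z_\eta$ is bounded below by Lemma \ref{lm:lower}. For $r=0$, these estimates and the upper bound force $\theta/T\to0$ for each of the crossings, when $s\to0$ and then $\eps,\eta\to0$. The same estimates now give the lower bound for the $F^r_{q_s}$-length of this geodesic, for every $r$. By Lemma \ref{lm:crofton}, that length is $\ell^r_{q_s}(\gamma)$.
\end{proof}

Taking all $u_j=0$ and passing to the limit in the space of currents, we obtain:

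\begin{cor}\label{cor:liouville}
Every flat piece has a current $L_q$ such that $i(L_q,\cdot)=\ell^0_q$ and $i(L_q,L_q)=\frac\pi2\Area(q)$.
\end{cor}

\begin{thm}\label{thm:dense}
Every pair of functions as in Theorem \ref{thmA} is a pointwise limit of pairs $(\ell^1_{q_n},\ell^2_{q_n})$, where the $q_n$ are holomorphic $k$-differentials on closed surfaces. Likewise, for fixed $r$ and a measured lamination $\nu$ disjoint from $Z$, the function $\ell^r_q+i(\nu,\cdot)$ is a limit of functions $\ell^r_{q_n}$.
\end{thm}

\begin{proof}
Write $\nu^1=\sum a_j\nu_j$ and $\nu^2=\sum b_j\nu_j$, where the $\nu_j$ are mutually singular ergodic measures, closed leaves included. Then $(a_j,b_j)\in\mathfrak a^+$, so $(a_j,b_j)=(F^1(u_j),F^2(u_j))$ for some $u_j$.

By Lenzhen and Masur (\cite[Theorem C]{LM}), the ergodic measures of a minimal lamination are the limits of the components of a sequence of weighted multicurves. Apply this in the subsurface filled by each minimal component. We obtain disjoint weighted curves $w_j\beta_j\to\nu_j$, all disjoint from $Z$. Now use Proposition \ref{prop:plumb} with the numbers $w_ju_j$, and take a diagonal sequence. The second statement is proved in the same way.
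\end{proof}

\section{Limits of induced metrics}\label{sec:induced}

Let $\rho_n$ be a diverging sequence in one of the three families, with data $(X_n,q_n)$, metrics $g_n$ and lengths $\ell^r_n$. Put $t_n=\ell^0_n(\delta)$. After passing to a subsequence, the currents of the metrics $g_n$, divided by $t_n$, converge to a current $\mu^0\neq0$. We have $t_n\to\infty$. Otherwise, by \eqref{eq:upper}, the eigenvalues of every element would be bounded along a subsequence, and $\rho_n$ would not diverge (\cite{Par}). Moreover,
\begin{equation}\label{eq:area}
\frac\pi2\,\Area(g_n)/t_n^2\longrightarrow i(\mu^0,\mu^0)<\infty .
\end{equation}

\subsection{Comparison with the flat metric}

\begin{lemma}\label{lm:area}
For every $\eps>0$ there is $C_\eps$ such that every representation in the family satisfies
\[
0\leq\Area(g)-\Area(q)\leq\eps\Area(g)+C_\eps .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm:compact}, there is $\eps'>0$ such that $|q|_g^{2/k}\geq1-\eps$ wherever $|\kappa|\leq\eps'$. Hence $0\leq1-|q|_g^{2/k}\leq\eps+|\kappa|/\eps'$ everywhere. Integrate and use the Gauss--Bonnet formula.
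\end{proof}

\begin{prop}\label{prop:piece}
After passing to a subsequence and applying isotopies, there is a flat piece $(Z,q)$ such that:
\begin{enumerate}[i)]
\item $q_n/t_n^k\to q$ uniformly on compact subsets of $Z$;
\item $\Area(g_n)/t_n^2\to\Area(q)$;
\item on each $Z_\eta$, we have $g_n/t_n^2\to|q|^{2/k}$ and $\kappa_n\to0$ uniformly.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that the unmarked surfaces $X_n$ converge to a stable curve. Let $\iota_n$ be the asymptotically conformal embeddings into $X_n$ of an exhaustion of its smooth part. By \eqref{eq:area}, the differentials $q_n/t_n^k$ have bounded area. So a subsequence converges locally uniformly to a holomorphic differential $q$ of finite area, whose poles must have order less than $k$. Let $Z$ be the union of the components on which $q\not\equiv0$.

We first control the marking. A simple closed curve $\beta\subset Z$ avoiding the zeros has a collar of some width $2c>0$ for $|q|^{2/k}$. Since $g_n\geq|q_n|^{2/k}$, the curve $\iota_n(\beta)$ has a collar of $g_n$-width $ct_n$ for large $n$. As $\delta$ has length $t_n$, we get $i(\delta,\iota_n(\beta))\leq1/c$. Because $\delta$ fills, $\iota_n(\beta)$ lies in a finite set of isotopy classes. Apply this to the peripheral curves and to a finite filling system in each component of $Z$. By the Alexander method, the restrictions of the $\iota_n$ to a compact core of $Z$ lie in finitely many isotopy classes. Passing to a subsequence, we identify $Z$ with a fixed subsurface of $S$. This gives i).

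Next consider a neck $zw=s_n$ of $X_n$, with $s_n\to0$. Let $c_n$ be the constant coefficient of $q_n/t_n^k$ on it. Some curve of $\delta$ crosses the neck, so \eqref{eq:neck} gives $|c_n|^{1/k}\log(1/|s_n|)=O(1)$. By \eqref{eq:neckarea}, no area is lost in the necks. Thus $\Area(q_n)/t_n^2\to\Area(q)$, and ii) follows from Lemma \ref{lm:area}.

Finally write $g_n=e^{u_n}|q_n|^{2/k}$. Away from the zeros, $u_n$ is nonnegative, and it is subharmonic because $\kappa_n<0$. By Lemma \ref{lm:area}, its integral for the flat area form is $o(t_n^2)$. Each point of $Z_\eta$ is the center of a flat disc of radius comparable to $t_n$. The mean value inequality gives $u_n\to0$ uniformly on $Z_\eta$. Since $|q_n|_{g_n}\leq1+\kappa_n\leq1$, also $\kappa_n\to0$ there.
\end{proof}

\subsection{Convergence to a mixed structure}

\begin{thm}\label{thm:induced}
We have $\mu^0=L_q+\nu^0$, where $\nu^0$ is a measured lamination disjoint from $Z$.
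\end{thm}

\begin{proof}
Let $\gamma$ be homotopic into $Z$. Measuring an almost shortest representative that avoids the zeros, we get $i(\mu^0,\gamma)\leq\ell^0_q(\gamma)$ from Proposition \ref{prop:piece}. Lemma \ref{lm:lower} gives the opposite inequality. By Lemma \ref{lm:arcs}, $\mu^0=L_q+\nu^0$ with $\nu^0$ carried by geodesics disjoint from $Z$. By \eqref{eq:area}, Proposition \ref{prop:piece} and Corollary \ref{cor:liouville},
\[
i(L_q,L_q)+i(\nu^0,\nu^0)=i(\mu^0,\mu^0)=\frac\pi2\Area(q)=i(L_q,L_q).
\]
Hence $i(\nu^0,\nu^0)=0$.
\end{proof}

\section{Limits of eigenvalues}\label{sec:eigen}

In this section $r=1$ for general maximal representations, and $r\in\{1,2\}$ in the Hitchin cases.

\subsection{A gradient estimate}

\begin{prop}\label{prop:gradient}
If $0\neq v\in\xi(y)$, then $h_v$ has no zero and $|\nabla h_v|_g\geq|h_v|$.
\end{prop}

\begin{proof}
For $\Max_d$, the curve $\xi$ is the boundary of the maximal surface, and no point of it is orthogonal to a point of the surface (\cite[Section 3]{CTT}). So $h_v\neq0$. The equation $Q(v)=0$ reads $|\nabla h_v|^2=h_v^2+|v_N|_H^2$, where $v_N$ is the normal component.

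For $\G$ we have $h_v=v_0$ and $|\nabla h_v|^2=2|v_1|^2$. Put $R=2|v_1|^2-v_0^2$. From $Q(v)=0$ and \eqref{eq:flat},
\[
R=2|v_2|^2-2|v_3|^2,\qquad\partial R=-2\alpha_2v_2\bar v_1 .
\]
Consider the representations with data $(X,sq)$ for $s\in[0,1]$. Call $s$ \emph{good} if $v_0\neq0$ and $R>0$ everywhere, for all $y$ and all nonzero $v\in\xi(y)$. This is an open condition, since $(\widetilde S\times\partial\Gamma)/\Gamma$ is compact. For $s=0$, the curve $\xi$ is the Veronese curve and $|v_j|^2$ is proportional to $\binom{6}{3+j}$. So $0$ is good.

Let $s$ be a limit of good parameters. Up to the sign of $v$, we have $v_0\geq0$ and $R\geq0$. If $v_0$ had a zero, it would vanish identically by the strong maximum principle. Then $v_1=v_2=0$ by \eqref{eq:flat}, and $v_3=0$ by isotropy, which is absurd. So $v_0>0$.

Suppose that $R(p)=0$. At $p$ we then have $v_1\neq0$ and $\partial R=0$. Hence $v_2=0$, and so $v_3=0$. By \eqref{eq:flat}, $D'v_2=0$ and $D''v_2\neq0$ at $p$. Thus $p$ is a transverse zero of $v_2$, and this zero persists for nearby parameters. But for good parameters $|v_2|>|v_3|$ everywhere. This contradiction shows that $s$ is good. Therefore $1$ is good.
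\end{proof}

For $y\in\partial\Gamma$, choose $v\in\xi(y)$ and, in the Hitchin cases, a basis $v,w$ of $\xi^2(y)$. Define the \emph{Busemann functions}
\[
b^1_y=\log|h_v|,\qquad b^2_y=\log|v\wedge w|_H .
\]
Then $|\nabla b^1_y|\geq1$. By Lemma \ref{lm:compact}, $|\nabla b^2_y|\leq C$ with a uniform constant. If $y=\gamma^+$, then $b^r_y(\gamma p)=b^r_y(p)-\ell^r_\rho(\gamma)$.

\begin{lemma}\label{lm:descent}
Fix $\rho$ and $\gamma\neq1$, and let $y=\gamma^+$. Let $p_0,p_1,\dots$ be points of $\widetilde S$ such that $d_g(p_j,p_{j+1})\leq1$ and $b^1_y(p_j)-b^1_y(p_{j+1})\geq1/2$. Then there are integers $N_j\to\infty$ for which $d_g(p_j,\gamma^{N_j}p_0)$ is bounded. Consequently,
\[
b^r_y(p_0)-b^r_y(p_j)=N_j\ell^r_\rho(\gamma)+O(1).
\]
Moreover, $\ell^0_\rho\leq\ell^1_\rho$.
\end{lemma}

\begin{proof}
By compactness of $(\widetilde S\times\partial\Gamma)/\Gamma$, the function $b^1_y$ is Lipschitz and differs from $\log|v|_H$ by a bounded amount. So $(p_j)$ is a quasi-geodesic along which $|v|_H\to0$. Its endpoint must be $y$, and it therefore stays at bounded distance from the axis of $\gamma$.

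For the last assertion, take unit steps along the flow lines of $-\nabla b^1_y$. Each step lowers $b^1_y$ by at least $1$. Hence $N_j\ell^0_\rho(\gamma)-O(1)\leq j\leq N_j\ell^1_\rho(\gamma)+O(1)$.
\end{proof}

\subsection{Boundary curves at high energy}

\begin{prop}\label{prop:polygon}
Suppose that $(\rho_n,p_n)$ converges to the flat model, and let $y_n\in\partial\Gamma$. Suppose that $\xi_n(y_n)\to\R v$ and, in the Hitchin cases, that $\xi^2_n(y_n)\to L$. Up to the sign of $v$ and a cyclic shift of the indices, one of the following holds:
\begin{enumerate}[i)]
\item $v=ae_1+be_2$ with $a,b>0$, and $L=\Span(e_1,e_2)$;
\item $v=ae_1$ with $a>0$, and $L$ is contained in $\Span(e_4,e_1,e_2)\oplus V_0$ if $k=4$, and in $\Span(e_6,e_1,e_2)$ if $k=6$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the vector $v$.} Write $v=v'+\sum v^je_j$ with $v'\in V_0$. By Proposition \ref{prop:gradient}, we may assume that $h_v=\sum v^je^{-\chi_j}\geq0$ on $\C$. Going to infinity in the direction $-\zeta^j$ shows that $v^j\geq0$. The $v^j$ are not all zero, because $v$ is isotropic and $V_0$ is definite. Thus $h_v>0$, and $|\nabla\log h_v|\geq1$.

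The image of $\nabla\log h_v$ is the relative interior of the convex hull of the vectors $-\nabla\chi_j$ with $v^j>0$. The midpoint of two non-adjacent such vectors has norm at most $1/\sqrt2$. So the indices with $v^j>0$ are pairwise adjacent, and there are at most two of them. Isotropy then gives $v'=0$. This proves the proposition for general maximal representations. From now on the $\rho_n$ are Hitchin.

\emph{Step 2: the case $v=ae_1$.} For $k=4$ the claim is the inclusion $L\subset e_1^\perp$. For $k=6$, recall that the cross product of two weight vectors is nonzero exactly when their weights are distinct and add up to a weight of $V$. Hence the kernel of $w\mapsto e_1\times w$ is $\Span(e_6,e_1,e_2)$, and it contains $L$.

\emph{Step 3: if $v=ae_1+be_2$ with $a,b>0$, then $L\subset\Span(e_1,\dots,e_k)$.} Let $\Lambda_n$ be the closed curve formed by the vectors $v''\in\xi_n(y)$, $y\in\partial\Gamma$, with $h_{v''}(p_n)=1$. Step 1 applies to any sequence of boundary points. So $\Lambda_n$ lies in arbitrarily small neighborhoods of the polygon $\Pi=\bigcup_j[e_j,e_{j+1}]$.

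The map $v''\mapsto\nabla h_{v''}(p_n)$ has no zero on $\Lambda_n$, by Proposition \ref{prop:gradient}. Its winding number is constant along the path $(X_n,sq_n)$, $s\in[0,1]$. For $s=0$ it is $\pm1$, since the curve is then an orbit of the rotations about $p_n$. In the limit, this map sends $\Pi$ homeomorphically onto a regular $k$-gon. Therefore $\Lambda_n$ passes close to $e_1,\dots,e_k$ in cyclic order.

Suppose that $L=\Span(v,w)$ and that $w$ has a nonzero component in $V_0$. Choose a linear form $\phi$ with $(-1)^j\phi(e_j)>0$ for all $j$ and with $\phi(v)=0$. Adjust $\phi$ on $V_0$ so that $\phi(w)=0$. There are forms $\phi_n\to\phi$ that vanish on $\xi^2_n(y_n)$. For large $n$, the form $\phi_n$ changes sign at least $k$ times along $\Lambda_n$. So it vanishes on $\xi_n(y)$ for at least $k-1$ points $y\neq y_n$. This contradicts \eqref{eq:frenet}.

\emph{Step 4: conclusion for $k=6$.} Let $w=\sum w^je_j\in L$. The components of $v\times w$ along $e_2,e_3,e_6,e_1$ are nonzero multiples of $w^3,w^4,w^5,w^6$ respectively. These all vanish, so $L=\Span(e_1,e_2)$.

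\emph{Step 5: conclusion for $k=4$.} The space $\Span(e_1,\dots,e_4)$ has signature $(2,2)$. It contains exactly two isotropic planes through $v$, namely $\Span(e_1,e_2)$ and a second plane $L_v$. Suppose that $L=L_v$. Normalize $v\in\Pi$ and take a small ball $B$ around it, in the affine hyperplane containing $\Pi$. Let $I_n$ be the component of $\Lambda_n\cap B$ that contains the point corresponding to $y_n$.

By Step 3, for large $n$, each tangent line of $I_n$ is close either to the edge $[e_1,e_2]$ or to the line defined by $L_v$. The tangent line varies continuously, so the second alternative holds on all of $I_n$. Thus $I_n$ is an almost straight arc, transverse to the edge, which reaches $\partial B$. It does so at a definite distance from $\Pi$. This contradicts the fact that $\Lambda_n$ approaches $\Pi$.
\end{proof}

\begin{cor}\label{cor:step}
For every $\eps>0$ there is $\eps'>0$ with the following property. Let $\rho$ be in the family, with differential $q$, and suppose that $|\kappa(p)|<\eps'$. Then $\psi^r\leq(1+\eps)F^r_q$ at $p$. Moreover, for every $y\in\partial\Gamma$ there is a $g$-geodesic segment $c$ of length one, from $p$ to a point $p'$, such that $b^1_y(p)-b^1_y(p')\geq1/2$ and
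\[
b^r_y(p)-b^r_y(p')\geq(1-\eps)\int_cF^r_q .
\]
In the Hitchin cases the same segment works for $r=1$ and $r=2$.
\end{cor}

\begin{proof}
By Lemma \ref{lm:compact}, it suffices to check the statements with $\eps=0$ in the flat model, for the limits described in Proposition \ref{prop:polygon}. There $\psi^r=F^r$. In case i), let $u$ be the unit vector bisecting $\zeta$ and $\zeta^2$. In case ii), let $u=\zeta$. In both cases $v$ is an eigenvector of $\Psi(u)$ with eigenvalue $F^1(u)$, and $\Lambda^2L$ is an eigenline with eigenvalue $F^2(u)$. For $k=4$ in case ii), this uses $\chi_2(u)=\chi_4(u)=0$. Hence $b^r(0)-b^r(u)=F^r(u)$, and $F^1(u)\geq1$.
\end{proof}

\subsection{Convergence of the eigenvalues}
We return to the sequence $\rho_n$ of Section \ref{sec:induced}.

\begin{prop}\label{prop:inZ}
If $\gamma$ is homotopic into $Z$, then $\ell^r_n(\gamma)/t_n\to\ell^r_q(\gamma)$.
\end{prop}

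\begin{proof}
Apply \eqref{eq:upper} to an almost shortest representative in $Z$ that avoids the zeros. By Proposition \ref{prop:piece} and Corollary \ref{cor:step},
\begin{equation}\label{eq:limsup}
\limsup\ell^r_n(\gamma)/t_n\leq\ell^r_q(\gamma).
\end{equation}
For the lower bound we may assume that $\ell^0_q(\gamma)>0$. Fix $\eps>0$, then $\eta$ small, then $n$ large. Let $y=\gamma^+$, and build a path $p_0,p_1,\dots$ as follows. If $p_j$ lies over $Z_{\eta/2}$, use the segment of Corollary \ref{cor:step}; call this a \emph{flat step}. Otherwise, follow the flow line of $-\nabla b^1_y$ for length one. Lemma \ref{lm:descent} applies to this path and gives integers $N_j$. Below, $O(1)$ is independent of $j$, and $C$ is independent of $j$, $n$ and $\eps$.

Among the first $j$ steps, let $B_j$ be the number that are not flat, and let $l^r_j$ be the total $F^r_{q_n}$-length of the flat ones. A step that is not flat cannot reach $Z_\eta$, because $t_n$ is large. So Lemma \ref{lm:lower} gives
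\[
l^r_j\geq(1-\eps)\,t_nN_j\ell^r_q(\gamma)-O(1).
\]
A step that is not flat lowers $b^1_y$ by at least $1$ and changes $b^2_y$ by at most $C$. Summing over all the steps,
\begin{align*}
N_j\ell^1_n(\gamma)&\geq(1-\eps)^2\,t_nN_j\ell^1_q(\gamma)+B_j-O(1),\\
N_j\ell^2_n(\gamma)&\geq(1-\eps)^2\,t_nN_j\ell^2_q(\gamma)-CB_j-O(1),
\end{align*}
the second inequality being for the Hitchin cases.

Dividing the first inequality by $N_j$ and letting $j\to\infty$ gives the lower bound for $r=1$. Together with \eqref{eq:limsup}, it also gives $B_j\leq3\eps\,t_nN_j\ell^1_q(\gamma)+O(1)$. Substituting this into the second inequality, we get $\ell^2_n(\gamma)/t_n\geq\ell^2_q(\gamma)-C\eps\,\ell^1_q(\gamma)$ with a larger $C$. This is the lower bound for $r=2$.
\end{proof}

\begin{thm}\label{thm:eigen}
After passing to a subsequence, $\ell^r_n/t_n\to\ell^r_q+i(\nu^r,\cdot)\not\equiv0$, where the $\nu^r$ are measured laminations disjoint from $Z$. In the Hitchin cases, $c_k\nu^1\leq\nu^2\leq2\nu^1$.
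\end{thm}

\begin{proof}
\emph{Part I: the laminations.} We have $\ell^0_n\leq\ell^1_n\leq\ell^2_n\leq C\ell^0_n$. So the currents representing $\ell^r_n/t_n$ subconverge to nonzero currents $\mu^r$. By density of closed curves, $i(\mu^r,\cdot)\leq Ci(\mu^0,\cdot)$ on all currents. Proposition \ref{prop:inZ} and Lemma \ref{lm:arcs} give $i(\mu^r,\cdot)=\ell^r_q+i(\nu^r,\cdot)$, where $\nu^r\leq\mu^r$ is carried by geodesics disjoint from $Z$.

By Theorem \ref{thm:induced}, $i(\mu^0,\nu^0)=0$. It follows that
\[
i(\mu^0,\nu^r)=i(\nu^0,\nu^r)\leq i(\nu^0,\mu^r)\leq Ci(\nu^0,\mu^0)=0 .
\]
Hence $i(\nu^{r'},\nu^r)\leq Ci(\mu^0,\nu^r)=0$ for all $r,r'$. So the $\nu^r$ are transverse measures on a common lamination.

\emph{Part II: the inequalities.} Let $\sigma(a,b)$ be one of the two linear forms $b-c_ka$ and $2a-b$, and let $\nu$ be the signed measure $\sigma(\nu^1,\nu^2)$. Jordan projections lie in $\mathfrak a^+$, so
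\begin{equation}\label{eq:root}
\sigma\big(\ell^1_q(\gamma),\ell^2_q(\gamma)\big)+i(\nu,\gamma)\geq0\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
We must show that $\nu\geq0$.

First let $I$ be a short transversal to a minimal component that is not a closed leaf. By minimality, some leaf segment leaves $I$ on one side and returns to it from the other side, at two points bounding a subarc $J\subset I$ of almost full measure. The segment and $J$ form a closed curve $\gamma$ that is disjoint from $Z$ and from the other components. A lift of $\gamma$ crosses each leaf at most once, so $i(\nu,\gamma)=\nu(J)$. By \eqref{eq:root}, $\nu(J)\geq0$. Hence $\nu(I)\geq0$.

Now let $\beta$ be a closed leaf. Cut $S$ along $\partial Z$ and along all closed leaves, and let $W$ be the component on one side of $\beta$. We claim that $W$ contains essential arcs, from this side of $\beta$ to itself, whose contribution to \eqref{eq:root} is arbitrarily small.

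Suppose that $W\subset Z$. Choose a unit vector $u$ with $\sigma(F^1(u),F^2(u))=0$. By Poincar\'e recurrence, there is a straight segment in the direction $u$, of length $T>1$, with both endpoints $\eps$-close to the puncture corresponding to this side of $\beta$. Its lift joins the $\eps$-neighborhoods of two distinct added points $P,P'$. By Lemma \ref{lm:crofton}, $d^r(P,P')=TF^r(u)+O(\eps)$. So the corresponding arc contributes $O(\eps)$.

Suppose that $W$ is disjoint from $Z$. If it contains no leaf, any essential arc will do. Otherwise, go from $\beta$ to a nearest leaf in $W$. Follow that leaf until it returns very close to the starting point, cross back along a short transversal, and return to $\beta$. This arc has small transverse measure. It is essential when the leaf segment is long, because the leaves in $W$ stay at a positive distance from $\beta$. The claim follows.

Joining two such arcs, one on each side of $\beta$, gives a closed curve that crosses $\beta$ twice and crosses no other cutting curve. By \eqref{eq:root}, twice the weight of $\beta$ in $\nu$ is at least $-O(\eps)$. So this weight is nonnegative.
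\end{proof}

\section{Realization of mixed structures}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $g_t$ be the induced metric of $\rho_t$. Since $g_t\geq|tq|^{2/k}$, we have $\ell^0_{\rho_t}(\delta)\geq t^{1/k}\ell^0_q(\delta)$. By Lemma \ref{lm:area}, $\Area(g_t)=O(t^{2/k})$. The extremal lengths of the curves of $\delta$ on $X$ are fixed, so $\ell^0_{\rho_t}(\delta)=O(t^{1/k})$.

Along any sequence $t\to\infty$, the scale used in Section \ref{sec:induced} is therefore comparable to $t^{1/k}$. In Proposition \ref{prop:piece} we may take $\iota_n$ to be the identity. The flat piece is then all of $S$, with a positive multiple of $q$, and there is no lamination. Theorems \ref{thm:induced} and \ref{thm:eigen} show that every subsequence has a further subsequence with the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{thm:eigen}, every boundary point has the stated form. Every pair $(X,tq)$ corresponds to a Hitchin representation, so Theorem \ref{thmC} shows that all points with $Z=S$ lie in the boundary. The boundary is closed, by a diagonal argument. Theorem \ref{thm:dense} now gives the remaining points, as well as the density statement.
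\end{proof}

For the other components of $\Max_d$ we need one more lemma.

\begin{lemma}\label{lm:components}
Let $d\geq2$ and let $q$ be a quartic differential with simple zeros on $X$. Every component of $\Max_d$ contains a representation with data $(X,q)$.
\end{lemma}

\begin{proof}
We recall the description in \cite[Section 2]{CTT}. Maximal representations with conformal structure $X$ correspond to polystable Higgs bundles built from an orthogonal bundle $U$ of rank $d$ and a section $\beta$ of $K^2\otimes U\otimes\det U$. The quartic differential is a fixed multiple of $(\beta,\beta)$. The components are classified by the Stiefel--Whitney classes $w_1(U)$ and $w_2(U)$, with one exception. If $d=2$ and $w_1=0$, then $U=M\oplus M^{-1}$, and the invariant is $|\deg M|\leq2\deg K$. By adding trivial summands, it suffices to treat $d=2$.

Let $\pi:X'\to X$ be the double cover with class $w_1$, disconnected if $w_1=0$, and let $\tau$ be its involution. Choose one preimage of each zero of $q$. Let $E$ be the resulting divisor and put $M=\mathcal O(E)\otimes\pi^*K^{-2}$. The differential $q$ trivializes $M\otimes\tau^*M$. So $U=\pi_*M$ is an orthogonal bundle, and $U\otimes\det U\cong U$. A suitable multiple of the canonical section of $\mathcal O(E)$ gives a section $\beta$ whose quartic differential is $q$.

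If $w_1=0$, the choices of $E$ give every degree between $-2\deg K$ and $2\deg K$. If $w_1\neq0$, changing one preimage changes $w_2$ (\cite{Mum}). So all the invariants occur.

It remains to check stability. The section $\beta$ has no zero, and the polynomial $T^4-q$ is irreducible, because the zeros of $q$ are simple. The only proper invariant subbundles are therefore $\ker\varphi=\beta^\perp\subset U$ and its orthogonal complement. Both have degree $-2\deg K<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The convergence is given by Theorems \ref{thm:induced} and \ref{thm:eigen}. For the converse, by Theorem \ref{thm:dense} it suffices to realize $\ell^r_q$ for a holomorphic $k$-differential $q$ on a closed surface $X$. For $\Hit(\G)$ this is Theorem \ref{thmC}.

For a component of $\Max_d$, Lemma \ref{lm:components} and Theorem \ref{thmC} realize $\ell^r_q$ when $q$ has simple zeros. Such differentials are dense in $H^0(X,K^4)$. Moreover $\ell^r_q(\gamma)$ is continuous in $q\neq0$: it is upper semicontinuous by definition, and lower semicontinuous by Lemma \ref{lm:lower}. This completes the proof.
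\end{proof}

\begin{rmk}
The Hitchin hypothesis is needed for $r=2$. A representation in $\Max_1$ corresponds to two hyperbolic metrics, and $\ell^2_\rho$ is the larger of the two lengths. If $q$ is the square of a quadratic differential, then along the ray these two lengths converge, after rescaling, to the intersection numbers with its horizontal and vertical foliations (see \cite{Ouy}). The limit of $\ell^2_\rho$ is thus a maximum of two integrals along the flat geodesic. The length $\ell^2_q$ is the integral of the maximum, which is larger in general.
\end{rmk}

\end{document}
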